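\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,esint}
\usepackage{palatino}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The $p$-obstacle problem]{Regularity and classification results for the $p$-obstacle problem with $p$ slightly above two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Caffarelli's alternative for nonnegative solutions to
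$$\dv(|\nabla u|^{p-2}\nabla u)=\chi_{\{u>0\}}\quad\mbox{in }\Omega\subset\R^n,$$
in every dimension and for $2<p<p_n$, where $p_n>2$ depends only on $n$. At each free boundary point the blow-up is unique, and it is either a half-space solution or a multiple of a power of the distance from a linear subspace. In the first case the free boundary is locally a $C^{1,\alpha}$ hypersurface. In the second case the contact set has density zero, and such points are covered by $C^{1,\alpha}$ manifolds. The classical monotonicity formulas are replaced by a decay estimate for the linearized equation, which rests on the integrability of the inverse of the gradient.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of $\R^n$, $n\ge 2$, and let $p>1$. We study the free boundary $\Gamma(u):=\Omega\cap\partial\{u>0\}$ of weak solutions $u\in W^{1,p}_{loc}(\Omega)$ to the $p$-obstacle problem
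\begin{equation}\label{pO}\tag{$p$-$O$}
\begin{cases}
\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)=\chi_{\{u>0\}} & \mbox{in }\Omega\\
u\ge 0 & \mbox{in }\Omega .
\end{cases}
\end{equation}
The problem is invariant under the rescalings
$$u_{x_0,r}(x):=r^{-p'}u(x_0+rx),\qquad p'=\frac{p}{p-1}.$$
For $x_0\in\Gamma(u)$, their limits as $r\to0$ are called blow-ups.

\medskip

\noindent For $p=2$ the free boundary is described by Caffarelli's alternative \cite{Caf77,Caf98}. Either the blow-up is a half-space solution $\frac12((x\cdot e)^+)^2$ and $\Gamma(u)$ is a regular hypersurface near $x_0$, or the blow-up is one of the polynomials
\begin{equation}\label{PA}
P_A(x):=\tfrac12Ax\cdot x,\qquad A=A^T\ge0,\quad \tr A=1,
\end{equation}
and the contact set $\{u=0\}$ has density zero at $x_0$. Points of the second kind are covered by $C^1$ manifolds. We refer to \cite{CSV1,FS,Mon,PSU,W} for this theory and its refinements.

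Much less is known for $p\neq2$. The growth of the solutions and the porosity of $\Gamma(u)$ were obtained in \cite{KKPS}. Estimates for the Hausdorff measure of $\Gamma(u)$ were proved in \cite{LS} for $p>2$, see also \cite{CLRT} and the recent paper \cite{YZ}. The result closest to ours is due to Andersson \cite{And}: for $p>2$ the free boundary is a $C^{1,\beta}$ graph near $\mathcal H^{n-1}$-almost every one of its points. This leaves open whether Caffarelli's alternative holds, and to the best of our knowledge the question has not been answered for any $p>2$ in any dimension $n\ge3$. The difficulty is that the operator degenerates on the whole free boundary, and that neither the convexity of global solutions nor the monotonicity formulas of \cite{Mon,W} are available. For the different problem in which a $p$-superharmonic function lies above a nonconstant obstacle, free boundaries with corners exist for every $p\ne2$, see \cite{FKR}.

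\medskip

\noindent We answer the question in every dimension, for $p$ in a right neighbourhood of $2$. We begin with the classification of the blow-ups.

\begin{theorem}\label{thm1}
For every $n\ge2$ there is $p_n>2$ with the following property. Let $2<p<p_n$, let $u$ be a solution of \eqref{pO} and let $x_0\in\Gamma(u)$. Then $u_{x_0,r}$ converges in $C^1_{loc}(\R^n)$ as $r\to0$, and the limit is either
\begin{equation}\label{half}
\frac1{p'}\big((x\cdot e)^+\big)^{p'}
\end{equation}
for a unit vector $e$, or
\begin{equation}\label{cyl}
\frac1{p'}\,(n-m)^{-\frac1{p-1}}\dist(x,L)^{p'}
\end{equation}
for a linear subspace $L=L_{x_0}$ of dimension $m\in\{0,\dots,n-1\}$.
\end{theorem}

We call $x_0$ \emph{regular} in the first case and \emph{singular} in the second, and we denote by $\Sigma_m$ the set of singular points with $\dim L_{x_0}=m$. The structure of the free boundary is as follows.

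\begin{theorem}\label{thm2}
Let $2<p<p_n$ and let $u$ be a solution of \eqref{pO}. There is $c(n)>0$ such that, with $\alpha=c(n)(p-2)$:
\begin{itemize}
\item[$(i)$] the regular points form a relatively open subset of $\Gamma(u)$, and near each of them $\Gamma(u)$ is a $C^{1,1/4}$ hypersurface, with $u>0$ on one side and $u=0$ on the other;
\item[$(ii)$] if $x_0$ is singular, there is a constant $C$ such that
$$\dist(x-x_0,L_{x_0})\le C|x-x_0|^{1+\alpha}\qquad\mbox{for all $x\in\{u=0\}$ close to $x_0$};$$
\item[$(iii)$] the points of $\Sigma_0$ are isolated in $\{u=0\}$ and, for $m\ge1$, $\Sigma_m$ is contained in a countable union of $m$-dimensional manifolds of class $C^{1,\alpha}$.
\end{itemize}
In particular the contact set has density $\frac12$ or $0$ at every free boundary point.
\end{theorem}

\begin{remark}
The number $p_n$ comes from compactness arguments and is not explicit. We do not settle the case $p\ge p_n$. The condition $p>2$ is used in an essential way, in \eqref{mu} below.
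\end{remark}

\begin{remark}
The picture is more rigid than for $p=2$. Of the continuum \eqref{PA} only $n$ profiles survive, up to rotations. Moreover all the strata are of class $C^{1,\alpha}$, while for $p=2$ the estimates available for the intermediate strata have a logarithmic modulus, see \cite{CSV1,FS}.
\end{remark}

\noindent Let us explain why these results do not follow from the case $p=2$ by continuity. Compactness only shows that, at points which are not regular, the density of the contact set is small when $p$ is close to $2$. It need not vanish for a small perturbation of the obstacle problem. Indeed Savin and Yu \cite{SY2} constructed singular cones with contact set of positive density for the Alt--Phillips problem, for $n\ge4$ and exponents arbitrarily close to that of the obstacle problem. One has therefore to determine the effect of the perturbation to first order.

\medskip

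\noindent Our starting point is the method of Montoro, Muglia, Sciunzi and Vuono \cite{MMSV}, which in the scalar case goes back to Damascelli and Sciunzi \cite{DS}. One tests the linearized equation with a negative power of the gradient, and uses the sign of the source to turn the resulting second order estimate into integrability of $|\nabla u|^{-1}$, and then into weighted Sobolev and Poincar\'e inequalities. In \cite{MMSV} these inequalities lead to comparison principles. Here the method works up to the free boundary, and it shows that the coefficients of the linearized operator are $I+O(p-2)$ in every $L^t$, $t<\infty$, whatever the shape of the contact set. This allows us to prove that a small derivative $\partial_eu$ behaves at a singular point essentially like $r^{1-o(p-2)}$ or better. Since its natural size is $r^{1/(p-1)}$ and $p>2$, it disappears in the blow-up. The precise statement is Theorem \ref{key}.

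Some further ideas are borrowed from the literature. The linearization around $\frac12x_n^2$ to a thin obstacle problem is taken from \cite{FS,SY1}, and Lemma \ref{three} is a three annulus lemma in the spirit of \cite{Sim}. The regularity of flat free boundaries for $p>2$ is the core of \cite{And}, and we only include a short proof in our range. Expansions to first order in $p-2$ are used in \cite{LL} for the $C^{p'}$ conjecture. The selection of radial profiles among the polynomials \eqref{PA} was observed for cones of the Alt--Phillips problem in \cite{SY3}.

\medskip

\noindent The plan of the paper is the following. In Section \ref{sec2} we prove the weighted estimates and the decay estimate. In Section \ref{sec3} we carry out the blow-up analysis and prove Theorem \ref{thm1} and Theorem \ref{thm2}.

\section{Weighted estimates for the linearized equation}\label{sec2}

\subsection*{Notation}
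Unless otherwise stated, $C$ and $c$ are positive constants that depend only on $n$. We write $B_r=B_r(0)$ and $u_r=u_{0,r}$, and we set
$$\eps:=p-2,\qquad Z_u:=\{\nabla u=0\}.$$
We always assume $0<\eps\le\frac1{4n}$. Along a sequence $p_j$ we write $\eps_j=p_j-2$. If $L$ is a subspace, $\nabla_Lu$ is the projection of $\nabla u$ on $L$.

Solutions of \eqref{pO} satisfy interior $C^{1,\beta}$ estimates \cite{DiB,Tol}. Hence $\{u=0\}\subset Z_u$, and $u$ is smooth outside $Z_u$. Moreover, if $B_{2r}(y)\subset\Omega$, the Harnack inequality and the comparison principle give (see \cite{KKPS})
\begin{equation}\label{growth}
\sup_{B_r(y)}u\le Cr^{p'}\ \mbox{ if }u(y)=0,\qquad
\sup_{B_r(y)}u\ge cr^{p'}\ \mbox{ if }y\in\overline{\{u>0\}}.
\end{equation}
The exponent $\beta$ and all these constants can be taken independent of $p\in[2,3]$. We refer to the second inequality as nondegeneracy.

Let $\cS_p$ be the class of solutions in $B_{16}$ with $0\in\Gamma(u)$. It is stable under $u\mapsto u_r$ for $r\le1$, and it is bounded in $C^{1,\beta}(B_4)$ uniformly in $p$. If $p_j\to2$ and $u^j\in\cS_{p_j}$, a subsequence converges in $C^1(B_4)$ to a function $u\ge0$ with $0\le\Delta u\le1$ and $\Delta u=1$ in $\{u>0\}$. Thus $u$ solves the classical obstacle problem. By nondegeneracy $0\in\Gamma(u)$, and $u^j$ vanishes for large $j$ on any compact subset of the interior of $\{u=0\}$.

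For a solution $u$ we define
$$\cA_u:=|\nabla u|^{\eps}\Big(I+\eps\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}\Big)\ \mbox{ outside }Z_u,\qquad \cA_u:=I\ \mbox{ on }Z_u,\qquad \cB_u:=\frac{\cA_u-I}{\eps}.$$

\medskip

\noindent We first adapt to \eqref{pO} the arguments of \cite[Theorems 1.1 and 1.2]{MMSV} and \cite{DS}.

\begin{proposition}\label{weighted}
Let $u\in\cS_p$. Then $u\in W^{2,2}(B_3)$ and
\begin{equation}\label{west}
\int_{B_3\setminus Z_u}|\nabla u|^{p-\frac52}|D^2u|^2\,dx\le C,\qquad
\int_{B_2\cap\{u>0\}}|\nabla u|^{-\frac12}\,dx\le C .
\end{equation}
For every $e\in\R^n$, the function $\phi=\partial_eu$ solves $\dv(\cA_u\nabla\phi)=0$ in $B_3\cap\{u>0\}$. The functions $\phi^\pm$ are subsolutions of this equation in the whole of $B_3$, and
\begin{equation}\label{energy}
\int\cA_u\nabla\phi\cdot\nabla(\phi\zeta)\,dx=0\qquad\mbox{for all }\zeta\in C^1_c(B_3).
\end{equation}
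\end{proposition}

\begin{proof}
Set $w=|\nabla u|$ and $\cA=\cA_u$. Outside $Z_u$ we have $\dv(\cA\nabla\partial_iu)=0$ in the classical sense. For $\tau>0$ let $f(t)=(t-\tau)^+t^{-3/2}$, so that $tf'\ge-\frac12f$. Let $\zeta\in C_c^\infty(B_4)$ be equal to $1$ in $B_3$. The function $\zeta^2f(w)\partial_iu$ is supported away from $Z_u$. Testing with it and summing over $i$ we get
$$\int\zeta^2\big(f(w)Q+wf'(w)\,\cA\nabla w\cdot\nabla w\big)\,dx=-2\int\zeta\, wf(w)\,\cA\nabla w\cdot\nabla\zeta\,dx,$$
where $Q=\sum_i\cA\nabla\partial_iu\cdot\nabla\partial_iu$. Since $\cA\nabla w\cdot\nabla w\le Q$, the Cauchy--Schwarz inequality yields
$$\int\zeta^2f(w)Q\,dx\le16\int w^{3/2}\cA\nabla\zeta\cdot\nabla\zeta\,dx\le C.$$
As $Q\ge w^{p-2}|D^2u|^2$, the first estimate follows letting $\tau\to0$. In particular $D^2u\in L^2(B_3\setminus Z_u)$, because $p\le\frac52$. The fields $(1-\tau/w)^+\nabla u$ are therefore bounded in $W^{1,2}(B_3)$, and they converge uniformly to $\nabla u$. Hence $u\in W^{2,2}(B_3)$, and $D^2u=0$ a.e. in $Z_u$.

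Now let $\zeta\in C_c^\infty(B_3)$ be equal to $1$ in $B_2$, and test \eqref{pO} with $\zeta^2(\tau+w)^{-1/2}$. This is allowed because $\nabla u$ is bounded. Setting $X=\int_{\{u>0\}}\zeta^2(\tau+w)^{-1/2}dx$, we find
$$X\le C+\frac12\int_{B_3\setminus Z_u}\frac{\zeta^2w^{p-1}|D^2u|}{(\tau+w)^{3/2}}\,dx\le C+CX^{\frac12}\Big(\int_{B_3\setminus Z_u}w^{p-\frac52}|D^2u|^2dx\Big)^{\frac12}.$$
Thus $X\le C$, and the second estimate follows letting $\tau\to0$.

By the chain rule $\partial_e(w^{p-2}\nabla u)=\cA\nabla\phi$ a.e., so $\phi$ is a solution in $\{u>0\}$. Finally, the functions $(\pm\phi-\tau)^+$ are supported in the set where $\phi$ is a smooth solution. Hence they are subsolutions in $B_3$, and the equation can be tested with $\zeta(\pm\phi-\tau)^+$. Letting $\tau\to0$ we obtain the last two claims.
\end{proof}

Since $|\cB_u|\le C(1+|\log|\nabla u||)$ outside $Z_u$, we deduce from \eqref{west} that
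\begin{equation}\label{Bbound}
\|\cB_u\|_{L^t(B_2)}\le C(n,t)\qquad\mbox{for all }u\in\cS_p,\ t<\infty .
\end{equation}
We call a symmetric matrix field $\cA$ \emph{admissible} if $\rho I\le\cA\le CI$ in $B_2$ for a function $\rho\geq0$ with $\int_{B_2}\rho^{-2n}dx\le C$. By \eqref{west}, $\cA_u$ is admissible. Set $s=\frac{4n}{2n+1}$, and observe that its conjugate and Sobolev exponents satisfy $2<s'<s^*$. For an admissible $\cA$ and any vector field $F$, H\"older's inequality gives
\begin{equation}\label{holder}
\|F\|_{L^s(B_2)}^2\le C\int_{B_2}\cA F\cdot F\,dx .
\end{equation}

\begin{lemma}\label{compact}
$(i)$ Let $\cA$ be admissible and let $f\in W^{1,2}(B_2)$ be a bounded nonnegative subsolution of $\dv(\cA\nabla f)=0$. If $B_{2r}(y)\subset B_2$, then
\begin{equation}\label{moser}
\sup_{B_r(y)}f\le C(n,r)\|f\|_{L^2(B_{2r}(y))}.
\end{equation}
$(ii)$ Let $\cA_j$ be admissible, with $\cA_j\to I$ in $L^1(B_2)$. Let $\phi_j\in W^{1,2}(B_2)\cap L^\infty(B_2)$ be bounded in $L^2(B_2)$, and assume that $\phi_j^\pm$ are subsolutions for $\cA_j$. Then a subsequence converges to some $\phi\in W^{1,2}_{loc}(B_2)$ weakly in $L^2(B_2)$, weakly in $W^{1,s}_{loc}(B_2)$ and strongly in $L^t_{loc}(B_2)$ for all $t<\infty$. Moreover $\cA_j^{1/2}\nabla\phi_j$ and $\cA_j\nabla\phi_j$ converge to $\nabla\phi$ weakly in $L^2_{loc}(B_2)$.
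\end{lemma}

\begin{proof}
For $t\ge1$ the function $f^t$ is a subsolution. By the Sobolev inequality, \eqref{holder} and the Caccioppoli inequality, for $\zeta\in C_c^\infty(B_2)$ we have
$$\|\zeta f^t\|_{L^{s^*}}^2\le C\int\cA\nabla(\zeta f^t)\cdot\nabla(\zeta f^t)\,dx\le C\int f^{2t}|\nabla\zeta|^2dx .$$
Since $s^*>2$, Moser's iteration gives \eqref{moser}, as in \cite{Tru}. The same inequalities show that $\phi_j$ is locally bounded in $L^\infty\cap W^{1,s}$ and that $\cA_j^{1/2}\nabla\phi_j$ is locally bounded in $L^2$. Then $(ii)$ follows from Rellich's theorem, because $\cA_j$ and $\cA_j^{1/2}$ converge to $I$ in every $L^t$, $t<\infty$.
\end{proof}

Next we need a weighted Poincar\'e inequality with a good constant. We set
$$g:=c_n(1-|x|^2)^+,\qquad G:=\tfrac14(1-|x|^2)\,g,\qquad \omega:=\int G\,dx,$$
where $c_n$ is such that $\int g\,dx=1$. Note that $\nabla G=-xg$, and hence $\omega=\int x_i^2g\,dx$ for each $i$.

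\begin{lemma}\label{poincare}
Let $\cA_j$ be admissible, with $\cA_j\to I$ in $L^1(B_2)$. For $j$ large, every $\psi\in W^{1,2}(B_1)$ that is orthogonal in $L^2(g\,dx)$ to the affine functions satisfies
$$\int\psi^2g\,dx\le\frac34\int\cA_j\nabla\psi\cdot\nabla\psi\,G\,dx .$$
\end{lemma}

\begin{proof}
The operator $-g^{-1}\dv(G\nabla\,\cdot)=x\cdot\nabla-\frac14(1-|x|^2)\Delta$ is symmetric in $L^2(g\,dx)$ and does not increase the degree of a polynomial. On the leading term of a polynomial of degree $k$ it acts as $k+\frac14|x|^2\Delta$, whose eigenvalues are at least $k$. Therefore
\begin{equation}\label{gap}
\int|\nabla\psi|^2G\,dx\ge2\int\psi^2g\,dx
\end{equation}
for polynomials orthogonal to the affine functions. By dilation and density, \eqref{gap} holds for every $\psi$ with this orthogonality for which the two integrals are finite.

If the lemma fails, along a subsequence there are $\psi_j$ as in the statement with $\int\psi_j^2g\,dx=1$ and $\int\cA_j\nabla\psi_j\cdot\nabla\psi_j\,G\,dx\le\frac43$. By \eqref{holder}, $g\nabla\psi_j$ is bounded in $L^s(B_1)$. Integrating $\dv(|\psi_j|^sxg)$ over $B_1$ we get
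$$2c_n\int_{B_1}|\psi_j|^sdx\le s\int|\psi_j|^{s-1}|\nabla\psi_j|\,g\,dx+(n+2)\int|\psi_j|^sg\,dx .$$
So $\psi_j$ is bounded in $L^s(B_1)$ and $g\psi_j$ is bounded in $W^{1,s}(B_1)$. Up to a subsequence, $\psi_j\rightharpoonup\psi$ in $L^s$ and $g\psi_j\to g\psi$ in $L^{s'}$. Then $\int\psi^2g\,dx=1$ and $\psi$ is orthogonal to the affine functions. By lower semicontinuity $\int|\nabla\psi|^2G\,dx\le\frac43$, against \eqref{gap}.
\end{proof}

We now introduce the quantity that replaces the monotonicity formulas. For $u\in\cS_p$ and $e\in\R^n$ we set
$$J(\phi):=\int\phi^2g\,dx-2\Big(\int\phi\,g\,dx\Big)^2,\qquad \cJ_u(e):=J(\partial_eu)+\eps\fint_{B_2}|\partial_eu|^2dx .$$
The quadratic form $\cJ_u$ may be indefinite. We denote its eigenvalues by $\lambda_1(u)\le\dots\le\lambda_n(u)$. For $|e|=1$ and $A$ as in \eqref{PA} we have
\begin{equation}\label{Jbounds}
|\cJ_u(e)|\le C\fint_{B_2}|\partial_eu|^2dx,\qquad
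\big|\cJ_u(e)-\omega|Ae|^2\big|\le C\big(\eps+\|u-P_A\|_{C^1(B_2)}\big).
\end{equation}

We say that $u^j\in\cS_{p_j}$ is a \emph{singular sequence with limit $A$} if $p_j\to2$ and $u^j\to P_A$ in $C^1(B_2)$. We call it \emph{thin} if there is a subspace $Y$ of codimension at least two such that every compact subset of $B_2\setminus Y$ lies in $\{u^j>0\}$ for $j$ large. If $A$ has rank at least two the sequence is thin, with $Y=\ker A$.

\begin{theorem}\label{key}
Let $u^j$ be a thin singular sequence with limit $A\ne\frac1nI$, and let $a$ be the smallest eigenvalue of $A$. Let $e_j$ be unit eigenvectors of $\cJ_{u^j}$ such that $\cJ_{u^j}(e_j)\to\omega a^2$ and $\partial_{e_j}u^j\not\equiv0$ in $B_2$. Then
$$\liminf_{j\to\infty}\ \frac{\cJ_{u^j}(e_j)-\cJ_{u^j_{1/2}}(e_j)}{\eps_j\fint_{B_2}|\partial_{e_j}u^j|^2dx}>0 .$$
\end{theorem}

\begin{proof}
Call $R_j$ the quotient. We pass to a subsequence that realizes the lower limit, and then to further subsequences when needed. By \eqref{Jbounds} we may assume $e_j\to e$, with $Ae=ae$. Let $\phi_j$ be the positive multiple of $\partial_{e_j}u^j$ with $\fint_{B_2}\phi_j^2\,dx=1$. By \eqref{Bbound} and Proposition \ref{weighted}, we may assume that $\phi_j\to\phi$ as in Lemma \ref{compact}. The limit is harmonic in $B_2\setminus Y$, and hence in $B_2$, since $Y$ has zero capacity. Also $\fint_{B_2}\phi^2dx\le1$.

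Write $\phi^{(r)}(x)=\phi(rx)/r$. By scaling,
\begin{equation}\label{Rj}
\eps_jR_j=J(\phi_j)-\mu_jJ\big(\phi_j^{(1/2)}\big)+\eps_j\Big(1-4\mu_j\fint_{B_1}\phi_j^2\,dx\Big),
\end{equation}
where
\begin{equation}\label{mu}
\mu_j:=4^{p_j'-2}=1-\eps_j\log4+o(\eps_j).
\end{equation}
Expanding $\phi=\sum_lH_l$ in homogeneous harmonic polynomials, we have
$$J\big(\phi^{(r)}\big)=-r^{-2}H_0^2+\sum_{l\ge1}r^{2l-2}\int H_l^2g\,dx .$$
If $\phi\ne H_1$, it follows that $J(\phi)>J(\phi^{(1/2)})$, so $R_j\to+\infty$ and we are done. From now on we assume $\phi=b\cdot x$, possibly with $b=0$.

\medskip

\noindent\emph{Step 1: $Ab=ab$.} If $a>0$ this is clear, since $\partial_{e_j}u^j\to a\,e\cdot x$. Let $a=0$. As $e_j$ is an eigenvector, the bilinear form of $\cJ_{u^j}$ vanishes on $(e_j,e')$ for $e'\perp e_j$. Dividing by the norm of $\partial_{e_j}u^j$ and passing to the limit, we get $b\cdot Ae'=0$ for all $e'\perp e$. Since $Ae=0$, we conclude that $Ab=0$.

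\medskip

\noindent\emph{Step 2: the first order term.} Let
$$\nu:=\frac{Ax}{|Ax|},\qquad \cB:=(\log|Ax|)\,I+\nu\otimes\nu,\qquad T:=\int\cB b\cdot\nabla\big((b\cdot x)G\big)\,dx .$$
We claim that
\begin{equation}\label{claim}
D_j(r):=\frac r2\,\frac{d}{dr}J\big(\phi_j^{(r)}\big)\ge\eps_jT-o(\eps_j)\qquad\mbox{uniformly for }r\in[\tfrac12,1].
\end{equation}
It suffices to prove this along an arbitrary sequence $r_j\in[\frac12,1]$. The functions $u^j_{r_j}$ form a thin singular sequence with limit $A$, and $\phi_j^{(r_j)}$ is a multiple of $\partial_{e_j}u^j_{r_j}$ that converges to $b\cdot x$ as in Lemma \ref{compact}. Only these facts will be used, so we may take $r_j=1$.

Let $\cA_j=\cA_{u^j}$ and $\cB_j=\cB_{u^j}$. We have $\cB_j\to\cB$ pointwise outside $\ker A$, and by \eqref{Bbound} the convergence holds in every $L^t(B_2)$, $t<\infty$. We decompose
$$\phi_j=m_j+b_j\cdot x+\psi_j,$$
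with $\psi_j$ orthogonal in $L^2(g\,dx)$ to the affine functions. Then $b_j\to b$, $\nabla\psi_j\rightharpoonup0$ in $L^s(B_1)$, and $\int G\nabla\psi_j\,dx=\int\psi_j\,xg\,dx=0$. Set
$$\cE_j:=\int\cA_j\nabla\psi_j\cdot\nabla\psi_j\,G\,dx,\qquad k_j:=\int(x\cdot\nabla\phi_j)\,g\,dx=-\int\nabla\psi_j\cdot\nabla G\,dx .$$
We use \eqref{energy} with $\zeta=G$ and $\cA_j=I+\eps_j\cB_j$, and obtain
\begin{align*}
\int\phi_j(x\cdot\nabla\phi_j)g\,dx&=\int\cA_j\nabla\phi_j\cdot\nabla\phi_j\,G\,dx-\eps_j\int\phi_j\,\cB_j\nabla\phi_j\cdot x\,g\,dx\\
&=\omega|b_j|^2+\cE_j+\eps_j\int\big(\cB_jb_j\cdot(b_j+2\nabla\psi_j)\,G-\phi_j\,\cB_j\nabla\phi_j\cdot x\,g\big)dx\\
&=\omega|b_j|^2+\cE_j+\eps_jT+o(\eps_j).
\end{align*}
Moreover $\int\phi_j^2g\,dx=m_j^2+\omega|b_j|^2+\int\psi_j^2g\,dx$. By Lemma \ref{poincare} we deduce
\begin{equation}\label{Dj}
\begin{split}
D_j(1)&=\int\phi_j(x\cdot\nabla\phi_j-\phi_j)g\,dx-2m_j(k_j-m_j)\\
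&=\cE_j-\int\psi_j^2g\,dx+m_j^2-2m_jk_j+\eps_jT+o(\eps_j)\\
&\ge\tfrac14\cE_j-k_j^2+\eps_jT+o(\eps_j).
\end{split}
\end{equation}

To estimate $k_j$ we use that the sequence is thin. Fix a smooth $\zeta$ equal to $1$ near $Y\cap\overline{B_1}$. For $j$ large $(1-\zeta)G$ is supported in $\{u^j>0\}$, so it is a test function for the equation of $\phi_j$. Since $\int\cA_jb_j\cdot\nabla((1-\zeta)G)\,dx=O(\eps_j)$, we get
$$k_j=-\int\cA_j\nabla\psi_j\cdot\nabla G\,dx+O(\eps_j)=-\int\cA_j\nabla\psi_j\cdot\nabla(\zeta G)\,dx+O(\eps_j).$$
As $|\nabla G|^2\le CG$, the last integral is at most $C\|\zeta\|_{W^{1,2}(B_1)}\cE_j^{1/2}$ in absolute value. Since $Y$ has zero capacity, we can choose $\zeta$ so that $|k_j|\le\frac14\cE_j^{1/2}+O(\eps_j)$. Then $k_j^2\le\frac18\cE_j+O(\eps_j^2)$, and \eqref{claim} follows from \eqref{Dj}.

\medskip

\noindent\emph{Step 3: conclusion.} Integrating \eqref{claim} we find $J(\phi_j)-J(\phi_j^{(1/2)})\ge\eps_jT\log4-o(\eps_j)$. Hence, by \eqref{Rj} and \eqref{mu},
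$$\liminf_{j\to\infty}R_j\ge\big(T+\omega|b|^2\big)\log4+\Big(1-\fint_{B_2}\phi^2dx\Big).$$
If $b=0$ the right hand side is $1$. It remains to show that $T>-\omega|b|^2$ when $b\ne0$.

If $a=0$, then $\cB b=(\log|Ax|)\,b$ and $\log|Ax|$ is constant on the lines parallel to $b$. Thus $T=0$.

Let $a>0$. We may assume that $A$ is diagonal with entries $a=a_1\le\dots\le a_n$, and that $b$ points along the first axis. A direct computation, using $\tr A=1$, gives
$$\dv(\cB b)=\frac{\nu\cdot b}{|Ax|}\,\big(1+2a_1-2A\nu\cdot\nu\big).$$
Set $t_i=\fint_{\partial B_1}a_ix_i^2|Ax|^{-2}$. Since $A\ne\frac1nI$, we have $A\nu\cdot\nu>a_1$ a.e. Integrating by parts,
$$T=-\omega|b|^2\fint_{\partial B_1}\frac{a_1x_1^2}{|Ax|^2}\big(1+2a_1-2A\nu\cdot\nu\big)>-\omega|b|^2t_1 .$$
We finally check that $t_1\le1$. Let $i>1$ and consider a circle $x_1=\varrho\cos\theta$, $x_i=\varrho\sin\theta$, the other coordinates being fixed. On it $|Ax|^2=\varrho^2(\beta_1^2\cos^2\theta+\beta_i^2\sin^2\theta)$, where $\beta_l=(a_l^2+\tau)^{1/2}$ for some $\tau\ge0$. The mean of $(a_ix_i^2-a_1x_1^2)|Ax|^{-2}$ on this circle is
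$$\frac1{\beta_1+\beta_i}\Big(\frac{a_i}{\beta_i}-\frac{a_1}{\beta_1}\Big)\ge0 .$$
Therefore $t_1\le t_i$ for all $i$, and $t_1\le\sum_ia_it_i=1$.
\end{proof}

\section{Blow-up analysis and free boundary regularity}\label{sec3}

We start with the points at which the solution is close to a half-space solution. For $u\in\cS_p$ let
$$E(u):=\min_{|e|=1}\fint_{B_2}|\nabla_{e^\perp}u|^2dx .$$
We say that $u$ is \emph{$\eta$-flat} if $E(u)\le\eta$ and $u$ vanishes on a cap $B_2\cap\{x\cdot e\le-1\}$, for some unit vector $e$.

\begin{lemma}\label{flat}
There is $\eta_0=\eta_0(n)>0$ such that, if $\eps\le\eta_0$ and $u\in\cS_p$ is $\eta_0$-flat, then $E(u_{1/2})\le\frac12E(u)$. Moreover, for a unit vector $e$ that attains $E(u)$,
\begin{equation}\label{caps}
u=0\ \mbox{ in }B_1\cap\{x\cdot e\le-\tfrac14\},\qquad u\ge\tfrac1{64}\ \mbox{ in }B_1\cap\{x\cdot e\ge\tfrac14\}.
\end{equation}
In particular $u_{1/2}$ is $\eta_0$-flat.
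\end{lemma}

\begin{proof}
Suppose that the statement fails for $\frac1j$-flat solutions $u^j$, with $p_j\to2$. After rotations, $E(u^j)$ is attained in the direction of the $x_n$-axis. A subsequence converges to a solution $u$ of the classical problem which, in $B_2$, depends only on $x_n$. Since $0\in\Gamma(u)$, up to a reflection $u=\frac12(x_n^+)^2+\frac12((x_n+\tau)^-)^2$ for some $\tau\ge0$. Moreover $u$ vanishes on a cap of angular radius $\pi/3$. This cap lies in $\{x_n\le0\}$, so its closure contains the point $(0,\dots,0,-2)$. Hence $u=\frac12(x_n^+)^2$ in $B_2$, and \eqref{caps} holds for $j$ large.

Thus $E(u^j_{1/2})>\frac12E(u^j)$. It follows that, for some $i<n$ and along a subsequence, the multiple $\phi_j$ of $\partial_iu^j$ with $\fint_{B_2}\phi_j^2\,dx=1$ satisfies $4\fint_{B_1}\phi_j^2\,dx\ge\frac12$. By minimality $\int_{B_2}\phi_j\,\partial_nu^j\,dx=0$. The limit $\phi$ given by Lemma \ref{compact} vanishes for $x_n<0$, is harmonic for $x_n>0$, and is orthogonal to $x_n^+$ in $L^2(B_2)$. Its odd reflection is harmonic and has no terms of degree $0$ or $1$. Hence $\fint_{B_1}\phi^2dx\le\frac1{16}$, a contradiction.
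\end{proof}

The lemma remains true if $\eta_0$ is decreased, and we take $\eta_0$ as small as the next proof requires. By nondegeneracy there is $\eta_1=\eta_1(n)>0$ with this property: if $u$ is a solution in $B_{17}$ and
\begin{equation}\label{close}
\big\|u-\tfrac12((x\cdot e)^+)^2\big\|_{C^1(B_4)}<\eta_1\qquad\mbox{for some unit vector }e,
\end{equation}
then $u(y+\cdot)$ is $\eta_0$-flat for every $y\in\Gamma(u)\cap B_{1/2}$. We call $x_0\in\Gamma(u)$ a \emph{flat point} if some rescaling $u_{x_0,r}$ is defined in $B_{17}$ and satisfies \eqref{close}.

\begin{proposition}\label{regular}
Let $\eps\le\eta_0$ and let $x_0$ be a flat point. Then, near $x_0$, $\Gamma(u)$ is a $C^{1,1/4}$ hypersurface with $u>0$ on one side and $u=0$ on the other. At each of its points the rescalings converge to a function of the form \eqref{half}.
\end{proposition}

\begin{proof}
Let $u\in\cS_p$ be $\eta_0$-flat and set $v_i=u_{2^{-i}}$. By Lemma \ref{flat}, $E(v_i)\le2^{-i}\eta_0$. Let $e_i$ be the vector in \eqref{caps} for $v_i$. The components of $\nabla v_{i+1}$ orthogonal to $e_i$ and to $e_{i+1}$ both have $L^2(B_2)$ norm at most $C(2^{-i}\eta_0)^{1/2}$, while $\|\nabla v_{i+1}\|_{L^2(B_2)}\ge c$. Also $v_i(\frac38e_{i+1})>0$, so that $e_i\cdot e_{i+1}>-\frac23$. Therefore $|e_{i+1}-e_i|\le C(2^{-i}\eta_0)^{1/2}$, and $e_i$ converges at this rate to a unit vector $e$.

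For $\eta_0$ small, \eqref{caps} gives $u(te)\ge ct^{p'}$ and $u(-te)=0$ for $0<t<1$. By \eqref{moser}, $|\nabla_{e^\perp}v_i|\le C2^{-i/2}$ in $B_1$. Hence
$$\big|u(x)-u((x\cdot e)e)\big|\le C|x|^{p'+\frac12}\qquad\mbox{in }B_1 .$$
Every blow-up is thus a $C^1$ function of $x\cdot e$ which is positive exactly for $x\cdot e>0$. Integrating the equation we find \eqref{half}. Since $p'\le2$, the last estimate and nondegeneracy also give, in $B_{1/2}$,
$$u(x)>0\ \mbox{ if }x\cdot e>C|x|^{5/4},\qquad u(x)=0\ \mbox{ if }x\cdot e<-C|x|^{5/4}.$$
These conditions hold, with uniform constants, at all the free boundary points close to a flat point. As is well known, they imply that the free boundary is a $C^{1,1/4}$ graph there.
\end{proof}

We turn to the remaining points. Let $d(u):=\min_A\|u-P_A\|_{C^1(B_2)}$, with $A$ as in \eqref{PA}.

\begin{lemma}\label{near}
For every $\eta>0$ there is $\eps_0(n,\eta)>0$ such that, if $\eps\le\eps_0$ and $x_0\in\Gamma(u)$ is not a flat point, then $d(u_{x_0,r})\le\eta$ for all sufficiently small $r$.
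\end{lemma}

\begin{proof}
Otherwise, by rescaling, we find $p_j\to2$ and solutions $u^j$ in $B_j$ such that $0\in\Gamma(u^j)$ is not flat and $d(u^j)>\eta$. A subsequence converges in $C^1_{loc}(\R^n)$ to a global solution $u$ of the classical problem, with quadratic growth and $0\in\Gamma(u)$. Such a solution is convex, see \cite{Caf98,PSU}. If $\{u=0\}$ has interior points, it has positive density at $0$. By Caffarelli's alternative the blow-up of $u$ at $0$ is then a half-space solution, and so $0$ is a flat point of $u^j$ for $j$ large. If $\{u=0\}$ has no interior points, then $\Delta u=1$ a.e., and $u=P_A$ by Liouville's theorem. Both cases give a contradiction.
\end{proof}

In order to use Theorem \ref{key} we have to produce thin sequences also when the limit has rank one. To this end we set
$$U_e(x):=\frac1{p'}|x\cdot e|^{p'},\qquad N(u):=\min_{|e|=1}\Big(\fint_{B_2}|u-U_e|^2dx\Big)^{\frac12},$$
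and we consider solutions $z\in W^{1,2}_{loc}(B_2)\cap L^2(B_2)$ of the thin obstacle problem
\begin{equation}\label{sig}
\Delta z\le0,\qquad \Delta z=0\ \mbox{ in }\{x_n\ne0\},\qquad z\ge0\ \mbox{ on }\{x_n=0\},\qquad z\Delta z=0 .
\end{equation}
Solutions of \eqref{sig} are continuous, and their odd part with respect to $x_n$ is harmonic. We recall two known facts.
\begin{itemize}
\item[$(T_1)$] If $z\not\equiv0$, then $\log\fint_{\partial B_r}z^2$ is a convex function of $\log r$, and it is affine only if $z$ is homogeneous. This is Almgren's monotonicity formula, see \cite{ACS,PSU}.
\item[$(T_2)$] The $2$-homogeneous solutions are harmonic polynomials \cite{GP}. There is $\gamma_0(n)\in(0,\frac12)$ such that no nonzero solution is homogeneous of degree $\lambda$ with $0<|\lambda-2|<\gamma_0$, see \cite{ACS,CSV2}.
\end{itemize}
Let $h(r):=r^{-4}\fint_{B_{2r}}z^2dx$. By $(T_1)$ and the Cauchy--Schwarz inequality,
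\begin{equation}\label{logconv}
h(\tfrac12)^2\le h(1)\,h(\tfrac14),\qquad\mbox{with equality only if $z$ is homogeneous.}
\end{equation}

\begin{lemma}\label{thin}
Let $u^j$ be a singular sequence whose limit has rank one, with $N_j:=N(u^j)>0$. Rotate each $u^j$ so that $N_j$ is attained at $U^j:=|x_n|^{p_j'}/p_j'$. Then a subsequence of $z_j:=(u^j-U^j)/N_j$ converges to a solution $z$ of \eqref{sig} with $h(1)\le1$, which is orthogonal in $L^2(B_2)$ to $x_ix_n$ for all $i<n$. Moreover:
\begin{itemize}
\item[$(i)$] $N(u^j_r)^2/N_j^2\to h(r)$ for every $r\in(0,1)$;
\item[$(ii)$] every compact subset of $B_2\setminus\{x_n=0,\ z=0\}$ lies in $\{u^j>0\}$ for $j$ large.
\end{itemize}
\end{lemma}

\begin{proof}
We have $N_j\to0$ and $u^j\to\frac12x_n^2$. Let $F_j(\xi)=|\xi|^{p_j}/p_j$. Since $\Delta_{p_j}U^j=1$,
$$\dv(\cA_j\nabla z_j)=-\frac{\chi_{\{u^j=0\}}}{N_j},\qquad \cA_j:=\int_0^1D^2F_j\big(t\nabla u^j+(1-t)\nabla U^j\big)\,dt .$$
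Here $c|\nabla U^j|^{\eps_j}I\le\cA_j\le CI$, so $\cA_j$ is admissible, and $\cA_j\to I$ pointwise in $\{x_n\ne0\}$. The function $z_j$ is a supersolution, and $z_j\le0$ on $\{u^j=0\}$. Hence $z_j^\pm$ are subsolutions, and $\int\cA_j\nabla z_j\cdot\nabla(z_j\zeta)\,dx\le0$ for $0\le\zeta\in C_c^1(B_2)$. Also $z_j\ge0$ on $\{x_n=0\}$.

Let $z$ be the limit given by Lemma \ref{compact}. The first three conditions in \eqref{sig} pass to the limit. By lower semicontinuity $\int\nabla z\cdot\nabla(z\zeta)\,dx\le0$, that is $z\Delta z\ge0$, and this gives the fourth condition. By weak convergence $h(1)\le1$.

Let $\bar e=(0,\dots,0,1)$, and let $e$ be a unit vector with $e\cdot\bar e\ge0$. Uniformly in $p$ we have
$$U_e-U_{\bar e}=|x_n|^{p'-2}x_n\,x\cdot(e-\bar e)+O(|e-\bar e|^{p'}),\qquad \|U_e-U_{\bar e}\|_{L^2(B_{2r})}\ge c(n,r)|e-\bar e| .$$
The minimality of $\bar e$ therefore implies that $z$ is orthogonal in $L^2(B_2)$ to the space $\mathcal R$ spanned by $x_ix_n$, $i<n$. As the odd part of $z$ is harmonic, the same orthogonality holds in every $B_{2r}$. Up to the sign, the vector that attains $N(u^j_r)$ is at distance $O(N_j)$ from $\bar e$. Hence
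$$\frac{N(u^j_r)^2}{N_j^2}\to r^{-4}\min_{R\in\mathcal R}\fint_{B_{2r}}|z-R|^2dx=h(r),$$
which is $(i)$.

Statement $(ii)$ is clear away from $\{x_n=0\}$. If $z\ge\tau>0$ in a ball compactly contained in $B_2$, then the subsolutions $(\tau-z_j)^+$ tend to zero in $L^2$ of that ball. By \eqref{moser} we get $z_j>0$, and so $u^j>0$, in the concentric ball of half the radius.
\end{proof}

\begin{lemma}\label{three}
Let $0<\gamma<\gamma_0$ and $\theta\in\{2^\gamma,2^{-\gamma}\}$. There is $\eta(n,\gamma)>0$ such that, if $u\in\cS_p$, $\eps\le\eta$ and $d(u)\le\eta$, then
$$N(u_{1/2})\ge\theta N(u)\quad\Longrightarrow\quad N(u_{1/4})\ge\theta N(u_{1/2}).$$
\end{lemma}

\begin{proof}
Otherwise the implication fails along a singular sequence $u^j$, and necessarily $N(u^j)>0$. If the limit has rank at least two, the three values of $N$ converge to the same positive number, which forces $\theta=1$. If it has rank one, Lemma \ref{thin} gives
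$$h(\tfrac12)\ge\theta^2\ge\theta^2h(1),\qquad h(\tfrac14)\le\theta^2h(\tfrac12).$$
By \eqref{logconv} these are equalities, and $z$ is a nonzero homogeneous solution of degree $2\mp\gamma$. This contradicts $(T_2)$.
\end{proof}

\begin{lemma}\label{decay}
There is $\delta=\delta(n)$, with $0<\delta<\min\{\gamma_0,\omega/(2n^2)\}$, such that the following holds. Let $u\in\cS_p$ with $\eps\le\delta$, $d(u)\le\delta$, $N(u)>0$ and
$$\frac{N(u_{1/2})}{N(u)},\ \frac{N(u_{1/4})}{N(u_{1/2})}\in[2^{-\delta},2^{\delta}].$$
Then every unit eigenvector $e$ of $\cJ_u$ with eigenvalue at most $\delta$ satisfies
\begin{equation}\label{step}
\cJ_{u_{1/2}}(e)\le\cJ_u(e)-\delta\eps\fint_{B_2}|\partial_eu|^2dx .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the statement fails for $\delta=\frac1j$, with $u^j$ and $e_j$. Then $\partial_{e_j}u^j\not\equiv0$ in $B_2$, and we may assume that $u^j$ is a singular sequence with limit $A$. By \eqref{Jbounds}, $A$ is not invertible and $\cJ_{u^j}(e_j)\to0$. We obtain a contradiction with Theorem \ref{key} as soon as a subsequence is thin.

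This has to be checked only if $A$ has rank one. In that case Lemma \ref{thin} gives $h(\frac12)=h(\frac14)=1\ge h(1)$. By \eqref{logconv} and $(T_2)$, $z$ is a nonzero harmonic polynomial, homogeneous of degree two, and it contains no terms $x_ix_n$ with $i<n$. Its restriction to $\{x_n=0\}$ is therefore a nonnegative quadratic form which is not identically zero. So $Y=\{x_n=0,\ z=0\}$ is a subspace of codimension at least two, and we conclude by Lemma \ref{thin} $(ii)$.
\end{proof}

The last ingredient is a Liouville theorem, which will be used in all dimensions up to $n$.

\begin{proposition}\label{liouville}
Let $n\ge1$ and $\kappa>0$. There is $\eta(n,\kappa)>0$ such that the following holds for $0<\eps\le\eta$. Let $v$ be a solution in $\R^n$ with $0\in\Gamma(v)$. Assume that for every $l\in\mathbb Z$ there is $A_l\ge\kappa I$ as in \eqref{PA} with $\|v_{2^{-l}}-P_{A_l}\|_{C^1(B_2)}\le\eta$. Then
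$$v=W:=\frac1{p'}\,n^{-\frac1{p-1}}|x|^{p'}.$$
\end{proposition}

\begin{proof}
For $\eta$ small, $v>0$ outside the origin. If $n=1$ we conclude by integrating the equation. Let $n\ge2$, let $\sigma>0$ be a small constant depending only on $n$, and call $a_l$ the smallest eigenvalue of $A_l$. Arguing by contradiction with Theorem \ref{key}, we find $c_0=c_0(n,\kappa,\sigma)\in(0,1)$ such that, for $\eta$ small,
$$a_l\le\tfrac1n-\sigma\quad\Longrightarrow\quad\lambda_1(v_{2^{-l-1}})\le\lambda_1(v_{2^{-l}})-c_0\eps .$$
Choose $l$ such that $\lambda_1(v_{2^{-l}})$ exceeds its infimum over $\mathbb Z$ by less than $c_0\eps$. Then $a_l>\frac1n-\sigma$. By \eqref{Jbounds}, for $\eta$ small we get $a_{l'}\ge\frac1n-2\sigma$ for all $l'\in\mathbb Z$. Thus all the matrices $A_{l'}$ are $C\sigma$-close to $\frac1nI$, and
$$S:=\sup_{x\ne0}|x|^{-p'}|v-W|\le C\sigma,\qquad |\nabla v-\nabla W|\le C\sigma|x|^{p'-1}.$$

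In the annulus $\{\frac14<|x|<4\}$, the functions $W$ and $v_r$, $r>0$, have gradients bounded away from zero. They are uniformly smooth solutions of
$$\Delta v+\eps\Psi(\nabla v,D^2v)=1,\qquad \Psi(\xi,X):=\frac{X\xi\cdot\xi}{|\xi|^2}+\frac{1-|\xi|^{-\eps}}{\eps},$$
and $\Psi$ is smooth for $\xi\neq0$, uniformly in $\eps$. By interior estimates for the linear equation solved by the difference,
\begin{equation}\label{schauder}
\|v_r-W\|_{C^2(\{1/2<|x|<2\})}\le C\|v_r-W\|_{L^2(\{1/3<|x|<3\})}\le CS .
\end{equation}
Taylor's formula then gives $\big|\dv(\cA_W\nabla(v_r-W))\big|\le C\eps S^2$ on $\partial B_1$. In terms of $y(t,\theta)=e^{-p't}(v-W)(e^t\theta)$, with $t\in\R$ and $\theta\in\partial B_1$, this reads
$$y_{tt}+(n+p')y_t+np'y+\frac1{p-1}\Delta_{\partial B_1}y=f,\qquad |f|\le C\eps S^2 .$$
On spherical harmonics of degree $k$ the operator is $(\partial_t-\alpha_k^+)(\partial_t-\alpha_k^-)$, where
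$$2\alpha_k^\pm=-(n+p')\pm\Big((n-p')^2+\frac{4k(k+n-2)}{p-1}\Big)^{\frac12}.$$
We have $\alpha_k^-\le-1$. The numbers $\alpha_k^+$ increase with $k$ and tend to $k-2$ as $\eps\to0$, and $\alpha_2^+\alpha_2^-=n\eps/(p-1)$. So $|\alpha_k^+|\ge c\eps$ for every $k$.

Since $y$ and $y_t$ are bounded, the coefficients of $y$ and $f$ in an orthonormal basis of spherical harmonics satisfy $|y_i|\le e^{-c\eps|t|}*e^{-|t|}*|f_i|$. By Minkowski's inequality,
$$\sup_t\|y(t,\cdot)\|_{L^2(\partial B_1)}\le\frac C\eps\sup|f|\le CS^2 .$$
Together with \eqref{schauder} this gives $S\le CS^2$. For $\sigma$ small we conclude that $S=0$.
\end{proof}

\noindent We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\delta$ be given by Lemma \ref{decay}. We choose $\eta$ small in terms of $n$ and $\delta$, in particular so that Lemma \ref{three} holds with $\gamma=\delta$. Then we choose $p_n$ so that $p_n-2\le\min\{\eta,\eta_0,\eps_0(n,\eta)\}$.

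Flat points are covered by Proposition \ref{regular}. Let $x_0=0$ be a point that is not flat, and set $v_i=u_{2^{-i}}$ and $N_i=N(v_i)$. By Lemma \ref{near} we have $v_i\in\cS_p$ and $d(v_i)\le\eta$ for $i\ge i_0$. By \eqref{Jbounds} we also have $\lambda_n(v_i)>\delta$. In the rest of this proof, and in the next one, $C'$ denotes constants that may depend on $u$, $p$ and the point.

\medskip

\noindent\emph{Step 1.} We show that there are $m\le n-1$ and $m$-dimensional subspaces $L_i$ such that, for $i$ large and $\alpha=c(n)\eps$,
\begin{equation}\label{goal}
\fint_{B_2}|\nabla_{L_i}v_i|^2dx\le C'2^{-4\alpha i},\qquad \lambda_{m+1}(v_i)\ge\frac\delta n .
\end{equation}

If some $N_i$ with $i\geq i_0$ vanishes, then $u=U_e$ near the origin and \eqref{goal} holds with $m=n-1$. Otherwise $N_{i+1}<2^\delta N_i$ for all $i\ge i_0$. Indeed, if this failed once, Lemma \ref{three} would give $N_i\to\infty$. By the same lemma, one of the following two cases occurs.

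\smallskip

\noindent\emph{Case 1: $N_{i+1}<2^{-\delta}N_i$ for all $i\ge i_0$.} Let $e_i$ attain $N_i$. We interpolate between the $L^2$ norm of $v_i-U_{e_i}$, which is at most $C'2^{-\delta i}$, and its $C^{1,\beta}$ norm, which is bounded. This gives \eqref{goal} with $m=n-1$ and $L_i=e_i^\perp$.

\smallskip

\noindent\emph{Case 2: $2^{-\delta}\le N_{i+1}/N_i\le2^\delta$ for all $i\ge i_1$, for some $i_1\geq i_0$.} Then Lemma \ref{decay} applies to every $v_i$ with $i\ge i_1$. If $\lambda_1(v_i)<0$, then \eqref{step} and \eqref{Jbounds} give $\lambda_1(v_{i+1})\le(1+c\eps)\lambda_1(v_i)$. By induction $\lambda_1(v_i)\to-\infty$, which is impossible. Hence all the forms $\cJ_{v_i}$, $i\ge i_1$, are nonnegative.

Let $S_m^i=\lambda_1(v_i)+\dots+\lambda_m(v_i)$, with $S_0^i=0$. Let $m$ be the largest integer such that $S_m^i\le\delta$ for some $i\ge i_1$. Then $m\le n-1$, and $\lambda_{m+1}(v_i)>\delta/n$ for all $i\ge i_1$. Let $L_i$ be spanned by the first $m$ eigenvectors of $\cJ_{v_i}$. The number $S_m^{i+1}$ is the smallest trace of $\cJ_{v_{i+1}}$ on an $m$-dimensional subspace. So, whenever $S_m^i\le\delta$, \eqref{step} and \eqref{Jbounds} give
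$$0\le S_m^{i+1}\le S_m^i-\delta\eps\fint_{B_2}|\nabla_{L_i}v_i|^2dx\le(1-c\eps)S_m^i .$$
By induction this holds for all large $i$, and \eqref{goal} follows.

\medskip

\noindent\emph{Step 2.} Consider the nonnegative form $K_i(e)=\fint_{B_2}|\partial_ev_i|^2dx$. By \eqref{Jbounds} and \eqref{goal}, its $(m+1)$-th eigenvalue is at least $c$. Since $K_{i+1}\le CK_i$, the form $K_{i+1}$ is at most $C'2^{-4\alpha i}$ on the unit vectors of both $L_i$ and $L_{i+1}$. Both spaces are thus within $C'2^{-2\alpha i}$ of the span of the first $m$ eigenvectors of $K_{i+1}$. Hence $L_i$ converges, at the same rate, to an $m$-dimensional subspace $L$. By \eqref{goal} and \eqref{moser},
\begin{equation}\label{tangential}
\sup_{B_r}|\nabla_Lu|\le C'r^{p'-1+2\alpha}\qquad\mbox{for $r$ small.}
\end{equation}

\medskip

\noindent\emph{Step 3.} Let $v$ be a limit in $C^1_{loc}(\R^n)$ of a subsequence of $v_i$. By \eqref{tangential}, $v$ is invariant under translations along $L$. For each $l\in\mathbb Z$, the function $v_{2^{-l}}$ is $\eta$-close in $C^1(B_2)$ to some $P_A$, and $\lambda_{m+1}(v_{2^{-l}})\ge\delta/n$. Consequently $|Ae|\le\eta$ for unit $e\in L$ and, by \eqref{Jbounds}, $A$ has $n-m$ eigenvalues larger than $2\kappa$, where $\kappa>0$ depends only on $n$ and $\delta$. Changing $A$ by $O(\eta)$, we may assume that $A=0$ on $L$ and $A\ge\kappa I$ on $L^\perp$.

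In particular $\{v=0\}=L$, so that $v$ is a solution of \eqref{pO} in $\R^n$. For $\eta$ small, Proposition \ref{liouville} applies to the restriction of $v$ to $L^\perp$ and shows that $v$ is the function \eqref{cyl}. This function does not depend on the subsequence and is invariant under the rescalings. Hence it is the limit of $u_r$ as $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The previous proof shows that the regular points are exactly the flat points. So $(i)$ follows from Proposition \ref{regular}.

Let $0$ be a singular point. By Theorem \ref{thm1}, $u(y)\ge c|y|^{p'}$ for small $y\in L^\perp$. If $x$ is small, $u(x)=0$ and $y$ is the projection of $x$ on $L^\perp$, then \eqref{tangential} gives $c|y|^{p'}\le C'|x|^{p'+2\alpha}$. Since $p'\le2$, this proves $(ii)$, and also the statement about $\Sigma_0$.

Let $m\ge1$. For $M\in\mathbb N$, let $\Sigma_{m,M}$ be the set of points $x\in\Sigma_m$ such that $B_{1/M}(x)\subset\Omega$ and, for all $r\le1/M$,
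\begin{gather*}
\sup_{B_r(x)}|\nabla_{L_x}u|\le Mr^{p'-1+\alpha},\qquad \sup_{B_r(x)}|\partial_eu|\ge\frac{|e|}{M}\,r^{p'-1}\quad\mbox{for all }e\perp L_x,\\
\dist(y-x,L_x)\le M|y-x|^{1+\alpha}\quad\mbox{for all }y\in B_r(x)\cap\{u=0\}.
\end{gather*}
By \eqref{tangential}, Theorem \ref{thm1} and $(ii)$, these sets cover $\Sigma_m$. Let $\Pi_x$ be the orthogonal projection on $L_x^\perp$. Take $x,y\in\Sigma_{m,M}$ with $r=|x-y|\le\frac1{2M}$, and a unit vector $e\in L_y$. Since $B_r(x)\subset B_{2r}(y)$,
$$\frac{|\Pi_xe|}{M}\,r^{p'-1}\le\sup_{B_r(x)}\big(|\partial_eu|+|\nabla_{L_x}u|\big)\le CMr^{p'-1+\alpha}.$$
Therefore, for all $x,y\in\Sigma_{m,M}$,
$$|\Pi_x-\Pi_y|\le C(n,M)|x-y|^\alpha,\qquad |\Pi_x(y-x)|\le C(n,M)|x-y|^{1+\alpha}.$$
By Whitney's extension theorem \cite[Chapter VI]{St} there is $F\in C^{1,\alpha}(\R^n;\R^n)$ with $F(x)=0$ and $DF(x)=\Pi_x$ for $x\in\Sigma_{m,M}$. By the implicit function theorem, near each $x\in\Sigma_{m,M}$ the set $\{\Pi_xF=0\}$ is an $m$-dimensional manifold of class $C^{1,\alpha}$, and it contains the nearby points of $\Sigma_{m,M}$. This proves $(iii)$.
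\end{proof}

\end{document}
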